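\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\MF}{MF}
\newcommand{\bC}{\mathbb C}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bL}{\mathbb L}
\newcommand{\cW}{\mathcal W}
\newcommand{\cS}{\mathcal S}
\newcommand{\cN}{\mathcal N}
\newcommand{\cK}{\mathcal K}
\newcommand{\Os}{\mathcal O}
\newcommand{\one}{\mathbf 1}
\newcommand{\hl}{\hat\ell}
\newcommand{\tr}{\mathsf t}
\newcommand{\SSp}{\mathrm{SS}}
\newcommand{\ssp}{\mathrm{ss}}

\title[Mirror symmetry for affine complete intersections]{Homological mirror symmetry for affine complete intersections from toric skeleta}
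\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Given a nondegenerate complete intersection in $\bC^m\times(\bC^*)^{n-m}$, we prove that its wrapped Fukaya category is equivalent to the category of graded matrix factorizations of the toric Landau--Ginzburg mirror proposed by Abouzaid, Auroux and Katzarkov. The dimension, the codimension and the regular triangulation are arbitrary. Earlier general results required $m=0$. The Lekili--Ueda conjecture on Milnor fibers of invertible polynomials is a special case. The main new tool is a coherent-constructible correspondence in which the cotangent bundle of a torus is replaced by $\bC^N$, and coherent sheaves by matrix factorizations.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Homological mirror symmetry (HMS) compares the Fukaya category of a symplectic manifold with a category of sheaves on a mirror space. For an affine variety the symplectic invariant is the wrapped Fukaya category. Its mirror is often the category of matrix factorizations of a Landau--Ginzburg model, that is, of a space $Y$ with a function $w$.

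Abouzaid, Auroux and Katzarkov \cite{AAK} constructed such a model for a complete intersection $Z$ in a toric variety $V$. The space $Y$ is toric, and it is determined by a triangulation of a Newton polytope. The function $w$ has one term for each equation of $Z$ and one more for each toric divisor of $V$.

When $V$ is a torus, the resulting conjecture is well understood. Lee \cite{Lee} proved it for curves in $(\bC^*)^2$ by gluing pairs of pants, following \cite{AAEKO, Bo}, and Pascaleff and Sibilla \cite{PS} gave another proof. Gammage and Shende \cite{GS}, together with Zhou \cite{Zh}, treated hypersurfaces in $(\bC^*)^n$ by computing a Lagrangian skeleton. Morimura, Sibilla and Zhou \cite{MSZ} treated complete intersections in $(\bC^*)^n$. See \cite{Koz, HS, Pa} for more recent work.

Much less is known once $V$ has a toric divisor, even for $V=\bC^n$. The most studied examples are the Milnor fibers of invertible polynomials, for which Lekili and Ueda \cite{LU1} formulated a precise conjecture. Special cases were proved in \cite{LU1, LU2, Ha}. Gammage \cite{Ga}, building on Nadler \cite{Na1}, proved its $\bZ/2$-graded form in many cases, and in general assuming a conjecture on deformations of Fukaya categories. We know of no result for general Newton polytopes.

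We prove HMS for every smooth \emph{affine} toric variety $V=\bC^m\times(\bC^*)^{n-m}$. For a nondegenerate complete intersection $Z\subset V$ and any regular triangulation $T$, Theorem~\ref{main} gives an equivalence of $\bZ$-graded categories
\[
\cW(Z)\simeq \MF(Y_T,w).
\]
The case $m=0$ recovers the theorems of \cite{Lee,GS,MSZ}, which we do not use. The case of a simplex with $m=n$ is the Lekili--Ueda conjecture.

In Section 3 we show that $\cW(Z)$ is the partially wrapped Fukaya category of an affine space $\bC^N$, stopped at a Legendrian $\Lambda_T$ which is read off from $T$. One ingredient is a symplectic Kn\"orrer periodicity in any codimension. For hypersurfaces this idea is due to \cite{AAK, Je}. The other is a tropical computation of a core, which adapts the tailoring of \cite{Mi, Ab} and the potentials of \cite{Zh}.

In Section 4 we compute the category of this Legendrian. The coherent-constructible correspondence \cite{FLTZ, Ku} turns a matrix factorization into a curved complex of sheaves on a torus. We fold each circle of the torus onto an interval, which cancels the curvature, and we identify sheaves on the resulting cube with microsheaves on $\bC^N$. For $N=1$ this is the description of a marked disc by matrix factorizations in \cite{DK}.

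We do not treat a non-affine $V$. There $Z$ is in general not exact, and our methods do not apply. Regularity of $T$ is used only in Section 3.

\section{Review of complete intersections, toric stacks, and mirror symmetry}

Fix $0\le m\le n$ and $r\ge1$. Let $f_1,\dots,f_r\in\bC[z_1,\dots,z_n]$ have nonzero constant terms, and let $Z$ be their common zero locus in $V=\bC^m\times(\bC^*)^{n-m}$. Put $N=n+r$, $x=(z,t)\in\bC^N$, and
\[
W=t_1f_1(z)+\dots+t_rf_r(z).
\]
The Newton polytope $P$ of $W$ is called the Cayley polytope. We assume that it spans $\bR^N$ linearly. The system $f$ is \emph{nondegenerate} if, for each face of $P$ (including $P$), the sum of the terms of $W$ on that face has no critical point in $(\bC^*)^N$. This is a nonempty Zariski open condition on the coefficients, and it implies that $Z$ is smooth of codimension $r$.

We give $Z$ the Liouville structure of a closed affine embedding. Its tangent bundle is stably trivialized by $dz_1,\dots,dz_m$, $d\log z_{m+1},\dots,d\log z_n$ and the $df_j$, and this fixes gradings and orientations. All categories are $\bC$-linear. The symbols $\cW$ and $\MF$ denote idempotent complete pretriangulated categories.

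By a \emph{fan} we mean a simplicial fan $\Sigma$ in $\bR^N_{\ge0}$ with a nonzero lattice vector chosen on each ray, such that the set $A$ of these vectors spans $\bR^N$. We identify a cone with its set of chosen vectors. Define
\[
X_\Sigma=\bigcup_{\sigma\in\Sigma}\{y\in\mathbb A^A: y_\beta\neq0\text{ for }\beta\notin\sigma\},\qquad w_i=\prod_{\alpha\in A}y_\alpha^{\alpha_i}\quad(1\le i\le N).
\]
The toric stack $Y_\Sigma$ is the quotient of $X_\Sigma$ by the subgroup of $\mathbb G_m^A$ that fixes every $w_i$.

Let $T$ be a regular triangulation of $P$ with lattice vertices. It need not be unimodular. The cones over its simplices form a fan, also denoted $T$. The mirror of \cite{AAK} is $Y_T$ with the superpotential
\[
w=(w_1+\dots+w_m)+(w_{n+1}+\dots+w_{n+r}).
\]
We have used the torus action to make all coefficients equal to $1$. Let $\Gamma\subset\mathbb G_m^A$ be the subgroup that fixes $w_{m+1},\dots,w_n$ and scales all terms of $w$ by one character $\chi$. We write $\MF(Y_T,w)$ for the category of $\Gamma$-equivariant matrix factorizations of $w$ on $X_T$. It is $\bZ$-graded, with $[2]$ equal to the twist by $\chi$.

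\begin{theorem}\label{main}
For every nondegenerate system $f$ and every regular triangulation $T$ of $P$, there is an equivalence $\cW(Z)\simeq\MF(Y_T,w)$.
\end{theorem}

An invertible polynomial, minus $1$, is nondegenerate, and its Cayley polytope is a simplex. So the conjecture of \cite{LU1} follows.

\begin{corollary}
Let $(a_{ij})$ be an $n\times n$ matrix of nonnegative integers with nonzero determinant, and let $Z=\{\sum_i\prod_j z_j^{a_{ij}}=1\}\subset\bC^n$. Then $\cW(Z)$ is equivalent to the category of $\Gamma$-equivariant matrix factorizations of $y_0y_1\cdots y_n+\sum_j\prod_i y_i^{a_{ij}}$ on $\mathbb A^{n+1}$.
\end{corollary}

\begin{remark}
Suppose the $f_j$ are any regular functions on $V$, none vanishing identically on $\{0\}\times(\bC^*)^{n-m}$. Multiplying them by units and applying a monomial automorphism of $V$ makes them polynomials with nonzero constant terms. This affects only the gradings. The $\bZ/2$-graded statement of \cite{Lee} follows by collapsing gradings, since both $\bZ/2$-graded categories are split-generated by gradable objects: cocores on one side, and line bundles on toric strata on the other (by the proof of Lemma~\ref{generation}).
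\end{remark}

\begin{lemma}\label{reduction}
It suffices to prove Theorem~\ref{main} when $m=n$ and $r\ge2$.
\end{lemma}

\begin{proof}
Add a variable $z'$ and the equation $z'\prod_{i>m}z_i=1$. This presents $Z$, with the same stable trivialization, as a nondegenerate complete intersection in $\bC^{n+1}$. The new Cayley polytope is the join of $P$ with a segment, and we triangulate it by the join with $T$. The new mirror is $X_T\times\mathbb A^2$, with the same group $\Gamma$ and with superpotential
\[
w+y'\Big(y''+1+\sum_{m<i\le n}w_i\Big).
\]
The expression in parentheses is $\Gamma$-invariant, and we take it as a coordinate in place of $y''$. Kn\"orrer periodicity \cite{Hi} then identifies the two categories of matrix factorizations.
\end{proof}

From now on $m=n$ and $r\ge 2$, so that $w=w_1+\dots+w_N$. We use this formula to define $\MF(Y_\Sigma,w)$ for any fan.

Finally we describe the skeleton. Write $x_i=\sqrt{p_i/\pi}\,e^{2\pi\sqrt{-1}\theta_i}$, and let $\varpi(\theta,p)=x$. The Liouville form of $\bC^N$ is $\sum p_i\,d\theta_i$. For a fan $\Sigma$ put
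\[
\sigma^\perp=\{\theta\in\bR^N:\langle\alpha,\theta\rangle\in\bZ\text{ for }\alpha\in\sigma\},\qquad \bL_\Sigma=\bigcup_{\sigma\in\Sigma}\sigma^\perp\times\sigma\subset T^*\bR^N .
\]
This is the Lagrangian of \cite{FLTZ}. Its image $\bar\bL_\Sigma=\varpi(\bL_\Sigma)\subset\bC^N$ is the cone over a singular Legendrian $\Lambda_\Sigma\subset\partial_\infty\bC^N$.

\section{The wrapped Fukaya category of the complete intersection $Z$}

\subsection{Background on stops}
We use the following results of \cite{GPS2}. The core of a Liouville manifold $F$ is denoted $\mathfrak c_F$.
\begin{itemize}
\item[(W1)] For a Liouville hypersurface $F\subset\partial_\infty X$ we have $\cW(X,F)=\cW(X,\mathfrak c_F)$, and this category is invariant under deformation of the pair (Section 1.1).
\item[(W2)] If $\mathfrak f\subset\mathfrak g$ are stops and $\mathfrak g\setminus\mathfrak f$ is mostly Legendrian, then $\cW(X,\mathfrak f)$ is the quotient of $\cW(X,\mathfrak g)$ by the linking discs of the Legendrian part of $\mathfrak g\setminus\mathfrak f$ (Theorem 1.20).
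\item[(W3)] For a Weinstein pair $(X,F)$, attaching subcritical handles to $X$ away from $F$ does not change $\cW(X,F)$ (Corollary 1.29).
\item[(W4)] For $Z$ Weinstein, $\cW(Z)\simeq\cW(Z\times\bC^k,\mathfrak c_Z\times\partial_\infty\bR^k)$ (Theorems 1.5 and 1.13).
\end{itemize}

\subsection{The Liouville pair defined by $W$}
Let $B=\bC^n\times\mathbb P^{r-1}$. Normalize $d^c$ and $\arg$ so that $d^c\log|x_i|=d\arg x_i=d\theta_i$. A \emph{potential} is a smooth function $\varphi$ on $\bC^n\times(\bC^r\setminus0)$ such that $\varphi(z,ct)=\varphi(z,t)+\log|c|$ and $dd^c\varphi$ is K\"ahler on $B$. Then $d^c\varphi$ is a contact form on $\bC^n\times S^{2r-1}$. The hypersurface $F=\{W>0\}$ in this contact manifold projects isomorphically to $B\setminus\{W=0\}$, and on it the contact form is
\[
d^c\Phi,\qquad \Phi=\varphi-\log|W|.
\]
If $\Phi$ is exhausting with compact critical set, a high sublevel set of $\Phi$ is a Liouville hypersurface, which we also call $F$.

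We use two kinds of potentials. If $\varphi$ is torus invariant, put $p=\partial\varphi/\partial\log|x|$. The coordinates $(\theta,p)$ then embed the contact manifold in $\partial_\infty\bC^N$. If $\varphi=\psi(z)+\log|t|$, the contact manifold lies in the boundary at infinity of $(\bC^n,d^c\psi)\times\bC^r$. The standard potential $\varphi_1=|z|^2+\log|t|$ is of both kinds, and it defines a Liouville pair $(\bC^N,F)$.

\begin{lemma}\label{deform}
The following changes are deformations of this Liouville pair.
\begin{itemize}
\item[(a)] Replacing $f$ by another nondegenerate system with the same Cayley polytope.
\item[(b)] Replacing $\varphi_1$ by $(1-\epsilon)\varphi_0+\epsilon\varphi_1$ with $0<\epsilon\le1$. Here $\varphi_0$ is smooth, plurisubharmonic, torus invariant and homogeneous like $\varphi_1$, with $\partial\varphi_0/\partial\log|x|\in P$.
\item[(c)] Replacing $|z|^2$ by $\psi=|z|^2+C|f|^2$, with $C\ge0$.
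\end{itemize}
\end{lemma}

\begin{proof}
Each change is realized by a compact path, which in (a) we take to be semialgebraic. We must show that the critical points of $\Phi$, and in (c) those of $\psi$, stay in a compact set. Since $\{W=0\}$ is a smooth divisor in $B$, they cannot approach it while $z$ is bounded. It remains to bound $z$.

In (a) and (b), a critical point satisfies $z_i\partial_{z_i}W/W=2\epsilon|z_i|^2+O(1)$ and $t_jf_j/W\in[0,1]$, where $\epsilon=1$ in (a). Apply Lemma~\ref{infinity} with $\mu_j=t_j/(2\epsilon W)$. In (c), a critical point of $\Phi$ has $[t]=[\bar f]$ and $\bar z=\sum\mu_j\nabla f_j$, with $\mu_j=(\frac1{2|f|^2}-C)\bar f_j$. For $\psi$ the same equation holds with $\mu_j=-C\bar f_j$. Lemma~\ref{infinity} applies to both.
\end{proof}

\subsection{Kn\"orrer periodicity}

\begin{proposition}\label{knorrer}
$\cW(\bC^N,F)\simeq\cW(Z)$.
\end{proposition}

\begin{proof}
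For $\nu\ge0$ let $M_\nu=\{(z,v)\in\bC^n\times\bC^r: f(z)=\nu v\}$, with $\psi=|z|^2+|v|^2$. Consider the pair $(M_\nu\times\bC^r,F_\nu)$ defined by the function $t\cdot v$, so that
\[
\Phi=\psi+\log|t|-\log|t\cdot v|.
\]
For $\nu>0$ this is the pair of Lemma~\ref{deform}(c), with $C=\nu^{-2}$. For $\nu=0$ we have $M_0=Z\times\bC^r$. Over a compact set, the $M_\nu$ form a smooth family up to $\nu=0$.

As a function of $[t]$, $\Phi$ has a single critical point, which is a nondegenerate minimum. So the critical points of $\Phi$ are those of $\psi-\log|v|$ on $M_\nu$, with the same index and nullity. Where $|v|\ge1$ this function is strictly plurisubharmonic, and so index plus nullity is at most $n$.

A critical point with $|v|\le1$ is a critical point of $|z|^2$ on the fiber $f=\nu v$. For small $\nu$ the systems $f-\nu v$ are nondegenerate, so $z$ is bounded uniformly in $\nu$, by Lemma~\ref{infinity}. The map $v$ is a submersion there, so $|v|$ is also bounded away from $0$. Hence the values of $\Phi$ at these points are bounded uniformly for small $\nu\ge0$.

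Choose $c$ above this bound and above all critical values of $\Phi$ for $\nu=0$. Choose $c'\gg c$ above all critical values of $\psi$ on $M_0$. Put $F_\nu'=\{\Phi\le c\}$ and $M'_\nu=\{\psi\le c'\}$. For small $\nu\ge0$, the pairs $(M_\nu'\times\bC^r,F'_\nu)$ form a deformation of Liouville pairs.

Fix a small $\nu>0$, and perturb the functions to be Morse outside these sublevel sets. The core of $F_\nu$ is the union of the core of $F'_\nu$ with cells of dimension at most $n$. Since $r\ge2$, we have $n<N-1$, and these cells are subcritical. Also $M_\nu\times\bC^r$ is obtained from $M'_\nu\times\bC^r$ by attaching subcritical handles along $\partial M_\nu'\times\{0\}$, away from $F'_\nu$. By (W1)--(W3),
\[
\cW(\bC^N,F)\simeq\cW(M_\nu\times\bC^r,F'_\nu)\simeq\cW(M'_\nu\times\bC^r,F'_\nu)\simeq\cW(M'_0\times\bC^r,F'_0).
\]
For $\nu=0$, the function $\Phi$ is the sum of $|z|^2$ on $Z$ and a function of $(v,t)$ whose only critical points are its minima. The core of $F_0'$ is therefore $\mathfrak c_Z\times\{v=\bar t/\sqrt2,\ |t|=1\}$. The second factor is the boundary of a linear Lagrangian in $\bC^{2r}$, so (W4) applies. The stable trivializations given by $d(f-\nu v)$ vary continuously with $\nu$, and so the gradings and orientations agree.
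\end{proof}

\subsection{A tropical potential}
Let $A$ be the vertex set of $T$, and choose heights $\rho:A\to\bR$ that induce $T$. For large $s$ put
\[
W_\alpha=e^{-s\rho(\alpha)}x^\alpha,\qquad W=\sum_{\alpha\in A}W_\alpha,\qquad \ell_\alpha=s^{-1}\log|W_\alpha|.
\]
The $\ell_\alpha$ are affine functions of $u=s^{-1}\log|x|$ that do not depend on $s$. Since $\rho$ induces $T$, we can fix $\delta>0$ with the following properties.
\begin{itemize}
\item[(T1)] At every point, the $\alpha$ with $\ell_\alpha\ge\max\ell-4\delta$ form a simplex of $T$.
\item[(T2)] Given a simplex $\sigma$ and numbers $l_\alpha\in[-4\delta,0]$ for $\alpha\in\sigma$, there is a point $x'$, with $u(x')$ in a fixed bounded set, at which $\ell_\alpha=l_\alpha$ for $\alpha\in\sigma$ and $\ell_\beta\le-10\delta$ for $\beta\notin\sigma$.
\end{itemize}
By (T1), the dominant monomials on any face have linearly independent exponents. Hence $W$ is nondegenerate for large $s$, and by Lemma~\ref{deform}(a) we may work with it.

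Choose a smooth function $g$ that vanishes on $(-\infty,-4\delta]$, has $g',g''>0$ elsewhere, and satisfies $g(0)=1$ and $g(-\delta)<1/|A|$. Define a smoothing $\phi$ of $\max\ell$ by
\[
\sum_\alpha g(\hl_\alpha)=1,\qquad \hl_\alpha=\ell_\alpha-\phi .
\]
The monomials $t_j$ occur in $W$, so $\phi$ is smooth on $\bC^n\times(\bC^r\setminus0)$. We have $-\delta<\max\hl\le0$, and $\tau=\{\alpha:\hl_\alpha>-4\delta\}$ is a simplex. In the coordinates $u$,
\begin{equation}\label{hess}
\nabla\phi=\sum c_\alpha\alpha,\qquad c_\alpha=\frac{g'(\hl_\alpha)}{\sum_\beta g'(\hl_\beta)},\qquad \Hess\phi=\frac{\sum g''(\hl_\alpha)\,(d\hl_\alpha)^2}{\sum g'(\hl_\alpha)}.
\end{equation}
Fix $R>\delta$ such that $|z|^2\le e^{Rs}$ at the points of (T2). Put $\epsilon=e^{-2Rs}$, and define
\[
\varphi=(1-\epsilon)s\phi+\epsilon\varphi_1,\qquad E=\epsilon|z|^2 .
\]
This potential is allowed by Lemma~\ref{deform}(b). Its moment map is $p=\sum c_\alpha\alpha+O(\epsilon+E)$, and the image of $p$ contains $P$.

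Represent a point of $B$ by an $x$ with $\phi(x)=0$. Some $\ell_\alpha(x)$ exceeds $-\delta$, so $\varphi_1(x)\ge\frac12|z|^2-O(s)$. Hence, for $x'$ as in (T2),
\begin{equation}\label{compare}
\varphi(x)-\varphi(x')\ \ge\ -(1-\epsilon)s\,\phi(x')+\tfrac12E-O(e^{-Rs}).
\end{equation}

We now switch off the small monomials of $W$ on a compact set. Choose smooth cutoff functions with values in $[0,1]$, such that $\zeta_0$ rises from $0$ to $1$ on $[-3\delta,-2\delta]$, $\zeta_1$ falls from $1$ to $0$ on $[\frac12,1]$, and $\zeta_2$ rises from $0$ to $1$ on $[\frac14,\frac12]$. Put
\[
W'_\alpha=\zeta_0(\hl_\alpha)W_\alpha,\qquad W'=\sum W'_\alpha,\qquad \zeta=\zeta_1(E)\,\zeta_2\Big(|W'|\big/\big(\textstyle\sum|W'_\alpha|^2\big)^{1/2}\Big),
\]
and $\tilde W=(1-\zeta)W+\zeta W'$. On the support of $\zeta$ we have $W'/W=1+O(e^{-\delta s})$, and this support is compact in $B\setminus\{W=0\}$. So linear interpolation deforms $F$, through Liouville hypersurfaces, to $\tilde F=\{\tilde W>0\}$. The Liouville form of $\tilde F$ is $d^c\varphi-d\arg\tilde W$. Put $\tilde\Phi=\varphi-\log|\tilde W|$.

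Norms of vectors and covectors are taken in the K\"ahler metric of $\varphi$. We write $\lesssim$ for an inequality up to a factor polynomial in $s$. A quantity is \emph{negligible} if it is exponentially small in $s$.

\begin{lemma}\label{lyapunov}
For large $s$, the Liouville field of $\tilde F$ strictly increases $\tilde\Phi$ away from the critical points of $\tilde\Phi$. Near each critical point, $\tilde W=\sum_{\alpha\in\sigma}W_\alpha$ for a simplex $\sigma$. At that point $E$ is negligible, and $p=\sum_{\alpha\in\sigma}b_\alpha\alpha$, where the $b_\alpha=W_\alpha/\tilde W$ are real and bounded below by a positive constant.
\end{lemma}

\begin{proof}
Write $\tilde W=\sum\kappa_\alpha W_\alpha$, where $\kappa_\alpha=1-\zeta(1-\zeta_0(\hl_\alpha))$. Put
\[
b_\alpha=\kappa_\alpha W_\alpha/\tilde W,\qquad b=\max|b_\alpha|,\qquad D=p-\sum b_\alpha\alpha\in\bC^N .
\]
By \eqref{hess}, $\|d\hl_\alpha\|\lesssim1$ wherever $\hl_\alpha\ge-3\delta$. The same bound follows for $d\log(W_\alpha/W_\beta)$ when $\hl_\alpha,\hl_\beta\ge-3\delta$, because this form is holomorphic. Also $\|dE\|^2=O(E)$. Hence $\|d\kappa_\alpha\|\lesssim1$. The form $d\kappa_\alpha$ vanishes unless $\hl_\alpha\le-2\delta$ and we are on the support of $\zeta$. It follows that
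\begin{equation}\label{error}
\Big\|\sum (W_\alpha/\tilde W)\,d\kappa_\alpha\Big\|\lesssim e^{-\delta s}.
\end{equation}
This has two consequences. The Liouville field differs from the gradient of $\tilde\Phi$ by $\lesssim e^{-\delta s}$, and it equals the gradient where $\tilde W$ is holomorphic. Moreover, if $\xi\in\bR^N$ generates a vector of norm $\lesssim1$ under the torus action, then $|\langle D,\xi\rangle|\lesssim\|d\tilde\Phi\|+e^{-\delta s}$.

We test $D$ on two kinds of vectors. Let $\alpha^\vee$, for $\alpha\in\tau$, be vectors dual to $\tau$, chosen from a finite list. For $\beta\notin\tau$ we have $c_\beta=0$ and $|b_\beta|\le be^{-3\delta s}$. So
\begin{equation}\label{test1}
\langle D,\alpha^\vee\rangle=c_\alpha-b_\alpha+O(\epsilon+E+be^{-\delta s}).
\end{equation}
Next take $x'$ from (T2), with $\ell_\alpha(x')=\hl_\alpha(x)$ for $\alpha\in\tau$, so that $\phi(x')=0$. Put $\xi=\log|x|-\log|x'|$. By convexity, $\langle p,\xi\rangle\ge\varphi(x)-\varphi(x')$. We have $\langle\alpha,\xi\rangle=0$ for $\alpha\in\tau$. For $\beta\notin\tau$ we have $|b_\beta\langle\beta,\xi\rangle|\le b\,e^{s(\hl_\beta+\delta)}s(|\hl_\beta|+O(1))$. By \eqref{compare},
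\begin{equation}\label{test2}
\operatorname{Re}\langle D,\xi\rangle\ge\tfrac12E-O\big((1+b)e^{-\delta s}\big).
\end{equation}
Where some $x_i=0$, this is read by continuity. Where $E\le1$, the vectors generated by $\alpha^\vee$ and $\xi$ have norm $\lesssim1$. Indeed, $\xi$ is in the kernel of $\Hess\phi$, its entries are at most $O(s)$, and a very negative entry $\xi_i$ enters $\Hess\varphi_1$ with a factor $e^{2\xi_i}$.

Now suppose that $x$ is a critical point outside the support of $\zeta$, or that $x$ is in the support and $\|d\tilde\Phi\|\le e^{-\delta s/2}$. In the first case $D=0$, and \eqref{test1} gives $b=O(1+E)$. In the second case $E\le1$ and $b=O(1)$. In both cases \eqref{test2} shows that $E$ is negligible. Then \eqref{test1} shows that every $b_\alpha-c_\alpha$ is negligible.

The number $c_\alpha$ is bounded below when $\hl_\alpha\ge-3\delta$, while $b_\alpha$ is negligible when $\hl_\alpha\le-2\delta$. So no $\hl_\alpha$ lies in $[-3\delta,-2\delta]$. The $c_\alpha$ are nonnegative with sum $1$, so the argument of $\zeta_2$ is at least $1-o(1)$. Thus $\zeta=1$ near $x$, and the first case does not occur. Near $x$ we get $\tilde W=\sum_{\alpha\in\sigma} W_\alpha$, with $\sigma=\{\hl_\alpha>-2\delta\}$.

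So wherever $\tilde W$ fails to be holomorphic, $\|d\tilde\Phi\|>e^{-\delta s/2}$, which dominates \eqref{error}. This proves the first claim. At a critical point $D=0$. The $b_\alpha$ are then real by linear independence, and they are close to the $c_\alpha$.
\end{proof}

\subsection{The core}

\begin{lemma}\label{core}
The core of $\tilde F$ is $\Lambda_T$.
\end{lemma}

\begin{proof}
Let $\Lambda_\sigma$ be the stratum of $\Lambda_T$ where $\theta\in\sigma^\perp$ and $p$ is in the relative interior of the simplex $\sigma$. Take $x\in\Lambda_\sigma$ with $\phi(x)=0$. Take $x'$ from (T2), with $\ell_\alpha(x')=\max(\hl_\alpha(x),-4\delta)$ for $\alpha\in\sigma$. Then
\[
\varphi(x)-\varphi(x')\le\langle p,\log|x|-\log|x'|\rangle\le0 .
\]
The equation defining $\phi$ gives $\phi(x')\le-c\sum_{\beta\notin\sigma}g(\hl_\beta(x))$ for a constant $c>0$. By \eqref{compare}, $E$ is negligible, and so is $g(\hl_\beta)$ for $\beta\notin\sigma$. In particular $\hl_\beta<-3\delta$ for these $\beta$. The $W_\alpha$ with $\alpha\in\sigma$ are positive at $x$. So near $x$ we have $\zeta=1$ and $\tilde W=\sum_{\alpha\in\sigma}\zeta_0(\hl_\alpha)W_\alpha$, and $x\in\tilde F$.

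In the coordinates $(\theta,p)$, the Liouville flow is
\[
\dot p=p-\partial_\theta\arg\tilde W,\qquad \dot\theta=\partial_p\arg\tilde W .
\]
Where $\tilde W$ involves only the monomials of $\sigma$, the vector $\partial_\theta\arg\tilde W$ lies in the span of $\sigma$, and $\arg\tilde W$ vanishes on $\{\theta\in\sigma^\perp\}$. Hence the flow is tangent to each $\Lambda_\sigma$. The compact set $\Lambda_T$ is therefore invariant, and it lies in the core.

By Lemma~\ref{lyapunov}, each critical point lies in some $\Lambda_\sigma$. Let $I$ index the coordinates that do not occur in the monomials of $\sigma$. Then $x_I=0$ at the critical point, and the Hessian of $\tilde\Phi$ is positive in the directions $x_I$. On $\{x_I=0\}$, in the real and imaginary parts of $\log x$, the Hessian is
\[
(\Hess\varphi-Q_b)\oplus Q_b,\qquad Q_b(\xi)=\sum b_\alpha\langle\alpha,\xi\rangle^2-\Big(\sum b_\alpha\langle\alpha,\xi\rangle\Big)^2 .
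\]
The form $Q_b$ is semipositive of rank $|\sigma|-1$, and its nonzero eigenvalues are bounded below. The form $\Hess\varphi$ is positive on $B$ and of size $O(1/s)$. So the first summand is nondegenerate on $B$, of index $|\sigma|-1$. The kernel of the second is tangent to the orbit of the torus that preserves the ratios of the $W_\alpha$, $\alpha\in\sigma$. This torus preserves $\tilde\Phi$ nearby, so $\tilde\Phi$ is Morse--Bott.

By Lemma~\ref{lyapunov}, the forward orbit of a point of the core converges to one of these critical tori. Near the torus, the class of $p$ modulo the span of $\sigma$ grows exponentially along the flow. So on the local stable manifold $p$ lies in this span, and $x_I=0$. Inside $\{x_I=0\}$, the invariant submanifold $\{\theta\in\sigma^\perp\}$ is tangent to all the stable and central directions, and so it contains the local stable manifold. Thus the orbit eventually lies in $\Lambda_\sigma$. By invariance it lies in $\Lambda_T$.
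\end{proof}

\begin{theorem}\label{Aside}
$\cW(Z)\simeq\cW(\bC^N,\Lambda_T)$.
\end{theorem}

\begin{proof}
Combine Proposition~\ref{knorrer}, Lemmas~\ref{deform} and \ref{core}, and (W1).
\end{proof}

\section{The Landau--Ginzburg mirror}

We now prove that $\cW(\bC^N,\Lambda_\Sigma)\simeq\MF(Y_\Sigma,w)$ for every fan. Until Section~\ref{last} we assume that $\Sigma$ is \emph{even}, meaning that $A\subset2\bZ^N$. Then each $w_i$ has a monomial square root, and $\bL=\bL_\Sigma$ is invariant under $\frac12\bZ^N$.

\subsection{Generating objects}
A \emph{graded sheaf} is a $\mathbb G_m^A$-equivariant quasi-coherent sheaf on $X_\Sigma$. On each affine chart it is a module graded by weights in $\bZ^A$. A $\Gamma$-equivariant factorization amounts to the following data: graded sheaves $E^j$ for $j\in\bZ$; commuting isomorphisms $u_1,\dots,u_N$ of degree $2$, where the weight of $u_i$ is opposite to that of $w_i$; and a map $d$ of degree $1$, commuting with the $u_i$, such that $d^2=\sum u_iw_i$.

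Let $\MF^\infty$ be the coderived category of factorizations. It is compactly generated by $\MF(Y_\Sigma,w)$; see \cite{EP, Hi}. A graded sheaf killed by all the $w_i$ defines a factorization with $d=0$, by adjoining the $u_i^{\pm1}$.

Call a cone $\sigma$ \emph{interior} if it meets $\bR^N_{>0}$. Equivalently, all the $w_i$ vanish on $V_\sigma=\{y_\alpha=0\text{ for }\alpha\in\sigma\}$. For $\theta\in\bR^N$ define a weight by
\[
k(\theta)_\alpha=\lceil\langle\alpha,\theta\rangle\rceil-1 .
\]
For $\sigma$ interior and $\theta\in\sigma^\perp$ generic, let $\Os_{\sigma,\theta}$ be the structure sheaf of $V_\sigma$ with its generator in weight $k(\theta)$. Let $\cK$ be the class of graded sheaves that vanish in every weight whose entries are all odd.

\begin{lemma}\label{generation}
\begin{itemize}
\item[(a)] The objects $\Os_{\sigma,\theta}$ split-generate $\MF(Y_\Sigma,w)$.
\item[(b)] Those for which $k(\theta)_\alpha$ is even for some $\alpha\in\sigma$ split-generate the same subcategory $\langle\cK\rangle$ as the coherent factorizations with components in $\cK$.
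\item[(c)] Let $\frac12\Sigma$ be the fan with vectors $\alpha/2$. Then $\MF(Y_{\frac12\Sigma},w)$ is the idempotent completion of $\MF(Y_\Sigma,w)/\langle\cK\rangle$.
\end{itemize}
\end{lemma}

\begin{proof}
For (a) and (b), we induct on a closed union of toric strata that supports the components of a coherent factorization $E$. Let $V_\sigma$ be an irreducible component of this union, and filter $E$ by the powers of its ideal. A high power gives a factorization with smaller support. The graded pieces live on $V_\sigma$, and they split according to the parities of the weight entries indexed by $\sigma$. So we may assume that $E$ lives on $V_\sigma$ and has fixed parities.

Restriction to the open orbit $O\subset V_\sigma$ is the quotient by the factorizations supported on smaller strata \cite[Theorem 1.10]{EP}. If $\sigma$ is not interior, then $w|_O$ is a nonempty sum of independent characters. It has no critical point, so $E|_O\simeq0$. If $\sigma$ is interior, then $w|_O=0$, and $E|_O$ is split-generated by line bundles with the given parities. Such a line bundle is determined by its weight entries indexed by $\sigma$, so it is the restriction of some $\Os_{\sigma,\theta}$. This proves (a).

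For (b), suppose that $E$ has components in $\cK$. If the fixed parities are all odd, then $E|_O=0$, because the remaining variables are invertible on $O$. Otherwise every sheaf on $V_\sigma$ with these parities lies in $\cK$, and the induction stays within $\cK$.

For (c), let $\pi$ take the part of a graded sheaf in which all weight entries are odd. It is an exact functor to graded sheaves for $\frac12\Sigma$, whose variables are the $y_\alpha^2$. Extension of scalars gives an exact left adjoint $\pi^*$ with $\pi\pi^*=\mathrm{id}$. The kernel and cokernel of $\pi^*\pi\to\mathrm{id}$ lie in $\cK=\ker\pi$. Applying both functors termwise gives inverse equivalences.
\end{proof}

\subsection{Microsheaves on $\bC^N$ as sheaves on a cube}
We work with unbounded derived categories of sheaves of vector spaces. Our microsupport $\SSp$ is the antipode of that in \cite{KS}, so the constant sheaf on $\{g>0\}$ has microsupport along $+dg$. With this convention no opposite category appears in \cite{GPS3}.

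From now on we translate $\bL$, $\sigma^\perp$ and $k(\theta)$ by one generic vector, without changing the notation. This rotates $\Lambda_\Sigma$. It ensures that no component of any $\sigma^\perp$ lies in a \emph{wall} $\{\theta_i\in\frac12\bZ\}$, and that $\bar\bL\cap\bR^N=\{0\}$.

Write $x=\xi+\sqrt{-1}\,q$. A sheaf on $\bR^N_q\times\bR_h$ is \emph{conic} if it is constant on the orbits of $(q,h)\mapsto(cq,c^2h)$, $c>0$. Let $\upsilon$ be the covector coordinate dual to $h$. Let $\cS$ be the category of conic sheaves modulo those with $\SSp\subset\{\upsilon\le0\}$. For $G\in\cS$ put
\[
\ssp(G)=\{\xi+\sqrt{-1}\,q\ :\ (q,h;\xi,1)\in\SSp(G)\text{ for some }h\}\subset\bC^N .
\]
Conicity forces $h=-q\cdot\xi/2$, which is the Legendrian lift for the Liouville form of $\bC^N$. Let $\cS_{\bar\bL}$ be the subcategory where $\ssp(G)\subset\bar\bL$. Let $Q=(0,\frac12)^N$.

\begin{lemma}\label{cube}
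\begin{itemize}
\item[(a)] $\cS_{\bar\bL}$ is compactly generated by $\cW(\bC^N,\Lambda_\Sigma)$, and the linking discs corepresent the microstalks.
\item[(b)] There is an equivalence $\cS\simeq\Sh(Q)$ with the following property. For $\eta\in Q$, $p\in\bR^N_{>0}$ and $\varepsilon\in\{\pm1\}^N$, we have $\varpi(\varepsilon\eta,p)\in\ssp(G)$ if and only if $(\eta,\varepsilon p)$ is in the microsupport of $G$ as a sheaf on $Q$.
\item[(c)] For $\vartheta\in\bR$ there is an autoequivalence $\rho_\vartheta$ of $\cS$ with $\ssp(\rho_\vartheta G)=e^{2\pi\sqrt{-1}\vartheta}\ssp(G)$. On an external product of sheaves on $(0,\frac12)$ it acts factor by factor.
\end{itemize}
\end{lemma}

\begin{proof}
(a) By \cite[Theorem 1.4]{GPS3}, the statement holds with $\cS_{\bar\bL}$ replaced by microsheaves on the Legendrian lift $\hat\bL$ of $\bar\bL$. Scaling contracts $\hat\bL$ to the covector $dh$ at the origin, so this category is the stalk of the sheaf of microsheaves there. Since $\bar\bL\cap\{q=0\}=\{0\}$, the set $\hat\bL$ is closed in the cosphere bundle, and it has only one point over the origin. By the refined microlocal cutoff lemma (\cite[Section 6.1]{KS}; see also \cite{Na2, NS}), the stalk consists of the germs of sheaves with microsupport in $\hat\bL$, modulo constant sheaves. By scaling again, it is the category of sheaves with microsupport in $\hat\bL$ that vanish for $h\ll0$.

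Every $G\in\cS$ has a canonical representative with $\SSp\subset\{\upsilon\ge0\}$ and with zero limit as $h\to-\infty$ \cite{Ta}. If $G\in\cS_{\bar\bL}$, this representative vanishes below the front of $\hat\bL$. Its microsupport outside $\hat\bL$ and the zero section lies in $\{\upsilon=0\}$. By involutivity \cite[Section 6.5]{KS}, that part is invariant under translation in $h$, and so it is empty. Thus the two categories agree.

(b) The homeomorphism $\hat q_i=q_i|q_i|$ turns the scaling into the linear one, and it preserves the condition $\SSp\subset\{\upsilon\le0\}$. The Fourier--Sato transform is an equivalence of conic sheaves on dual vector spaces. Suitably normalized, it acts on microsupports by $(v;v^*)\mapsto(v^*;-v)$ \cite[Theorems 3.7.9 and 5.5.5]{KS}. It therefore identifies $\cS$ with conic sheaves on $\{\upsilon>0\}$, that is, with sheaves on the hyperplane $\upsilon=1$.

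Where all $q_i\ne0$, the point $x$ goes to the point $(\xi_i/2|q_i|)_i$ with covector $(-q_i|q_i|)_i$. Parametrize the hyperplane by $(\frac12\cot2\pi\eta_i)_i$, with $\eta\in Q$. Then $\varpi(\theta,p)$, for $0<|\theta_i|<\frac12$, goes to the point $\eta_i=|\theta_i|$ with covector $\sum\operatorname{sign}(\theta_i)\,p_i\,d\eta_i$.

(c) A rotation is a product of shears, dilations and quarter turns. The first two are induced by diffeomorphisms of $\bR^N\times\bR$. The quarter turn is induced by Tamarkin's Fourier transform \cite{Ta}, whose kernel is the constant sheaf on $\{h+q\cdot q'\ge0\}$. These functors preserve conic objects and are compatible with convolution in $h$. Under (b), convolution corresponds to the external product.
\end{proof}

We identify $\cS$ with $\Sh(Q)$ from now on.

\subsection{Folding a curved sheaf}
Order $\bR^N$ coordinatewise, and let $\one=(1,\dots,1)$. A \emph{$\gamma$-sheaf} is a sheaf pulled back from the topology of upward closed open sets. The derived category $\Sh_\gamma$ of $\gamma$-sheaves consists of the sheaves with $\SSp\subset\{p\ge0\}$ \cite[Sections 3.5 and 5.2]{KS}. It is generated by the constant sheaves $P_a$ on the sets $a+\bR^N_{>0}$. A $\gamma$-sheaf $\cN$ has natural maps $\tr_c:\cN_\theta\to\cN_{\theta+c}$ for $c\ge0$.

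A graded module defines a $\gamma$-sheaf whose stalk at $\theta$ is its part of weight $k(\theta)$. The maps $\tr_c$ are multiplications by monomials, and $\tr_{e_i}$ is $w_i$. Applying this to the \v Cech complex of the toric affine cover gives an exact functor $\kappa$. The coherent-constructible correspondence \cite{FLTZ}, in the form of \cite[Theorem 1.2]{Ku}, is the equivalence
\begin{equation}\label{ccc}
\kappa: D(\text{graded sheaves})\xrightarrow{\ \sim\ }\Sh_\bL(\bR^N).
\end{equation}
(It is stated in \cite{Ku} for nonequivariant sheaves and $\bR^N/\bZ^N$. The form \eqref{ccc} follows because $\kappa$ commutes with forgetting and coinducing the torus action, and every object on either side is a retract of its image under the composite.)

A \emph{curved sheaf} $M$ consists of $\gamma$-sheaves $M^j$, commuting isomorphisms $u_i:M^j_{\theta+e_i}\to M^{j+2}_\theta$, and a map $d$ of degree $1$ commuting with them, such that $d^2=\sum u_i\tr_{e_i}$. The functor $\kappa$ takes factorizations to curved sheaves.

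For $a\le b\le a+\one$, let $K(a,b)$ be the external product of the one-variable curved sheaves
\[
\cdots\to P_{b_i}\to P_{a_i}\to P_{b_i-1}\to P_{a_i-1}\to\cdots,
\]
with $P_{a_i}$ in degree $0$. For a curved sheaf $M$, define a complex
\[
M[a,b]=\bigoplus_{I\subset\{1,\dots,N\}}M_{c_I}[-|I|],
\]
where $c_I$ has coordinates $b_i$ for $i\in I$ and $a_i$ otherwise. Its differential is the sum, with Koszul signs, of $d$ and the maps $\tr_{(b_i-a_i)e_i}$ and $u_i\tr_{(a_i+1-b_i)e_i}$. The curvatures cancel. If each stalk $M_c$ is replaced by the sections over $c+\bR^N_{>0}$, this complex becomes $\Hom(K(a,b),M)$.

Letting $a$ and $b$ vary, we get honest complexes of sheaves, on $Q$ and on $\bR^N$ respectively:
\[
(\Theta M)_\eta=M[-\eta,\eta],\qquad (UM)_\theta=M[\theta,\theta+\tfrac12\one].
\]
We call $\Theta$ the \emph{folding functor}. The functor $U$ has a left adjoint $\cN\mapsto\cN\otimes K$. It is obtained from $K(0,\frac12\one)$ by replacing each $P_c$ with the translate of $\cN$ by $c$. Since $\Sigma$ is even, the same formulas with $\tr_{e_i/2}=w_i^{1/2}$ define adjoint functors between complexes of graded sheaves and factorizations. They commute with $\kappa$.

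The functor $\cN\mapsto\Theta(\cN\otimes K)$ is exact and preserves sums. So it descends to a functor $\Sh_\gamma\to\cS$, which has a right adjoint $\Psi$.

Call a $\gamma$-sheaf $D$ \emph{small} if it is supported in a cube of side $1/(4N)$. The maps $\tr_{e_i/2}$ vanish on $D$. So $D$ defines a curved sheaf with $d=0$, and $D\otimes K$ splits as a sum of shifted translates of it. Thus, up to a shift of each summand,
\begin{equation}\label{split}
\Hom(D,\Psi G)=\bigoplus_{c\in\{0,1/2\}^N}\Hom(\Theta(D+c),G).
\end{equation}

\begin{lemma}\label{fold}
Let $M$ be a curved sheaf whose terms are constant on the strata of a locally finite hyperplane arrangement. Then $\Theta$ induces quasi-isomorphisms $\Hom(K(a,b),M)\to\Hom(\Theta K(a,b),\Theta M)$, and the natural map $UM\to\Psi\Theta M$ is an isomorphism. The functor $\Psi$ is conservative.
\end{lemma}

\begin{proof}
The natural map from $K(a,b)$ to the constant sheaf on the box $(a,b]$ becomes an isomorphism after folding. Indeed, in one variable its kernel is contractible. Let $O=\prod(a_i,b_i)\subset Q$ be an open box. In one variable, the complex $\bC_{(-b,a]}[-\eta,\eta]$ has cohomology exactly when $a<\eta<b$. Hence $\Theta K(-b,a)=\bC_O$.

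The sections over an open box of a term of $M$ are its stalk just above the lowest corner, and there is no higher cohomology. Applying this to each summand of $\Theta M$ gives
\[
\Hom(\bC_O,\Theta M)=\Gamma(O,\Theta M)=\Hom(K(-b,a),M).
\]
This identification is natural in $M$. For $M=K(-b,a)$ it matches the identity with the unit section, so it is the map induced by $\Theta$.

The first claim thus holds for the objects $K(-b,a)$ with $0\le a<b\le\frac12\one$. In one variable there are exact triangles $K(b,c)\to K(a,c)\to K(a,b)$ and isomorphisms $K(a,b)[1]\simeq K(b-1,a)$. Using these one variable at a time, we obtain every $K(a,b)$ from the objects above. This proves the first claim.

Since $P_\theta\otimes K=K(\theta,\theta+\frac12\one)$, the map $UM\to\Psi\Theta M$ becomes an isomorphism after applying $\Hom(P_\theta,-)$. The $P_\theta$ generate, so it is an isomorphism.

Suppose that $\Psi G=0$. By \eqref{split}, $\Hom(\Theta D,G)=0$ for all small $D$. The sheaf $\bC_{(-b,a]}$ has a finite filtration by small boxes. So $\Gamma(O,G)=0$ for every box $O$, and $G=0$.
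\end{proof}

\subsection{Microsupports}
Let $\Omega$ be an open conic set of nonzero covectors. An \emph{$\Omega$-lens} is the constant sheaf on a relatively compact region swept out by a monotone family of hypersurfaces, fixed outside the closure of the region, whose conormals lie in $\Omega$. Its microsupport lies in the union of $\Omega$ and the zero section. The microsupport of a sheaf $G$ misses $\Omega$ if and only if $\Hom(D,G)=0$ for every $\Omega$-lens $D$ \cite[Section 3]{GV}.

\begin{lemma}\label{lens}
Let $O\subset\bR^N$ be a sufficiently small open cube, and let $\Omega\subset O\times\bR^N_{>0}$ be open and conic. Then $\ssp(G)$ misses $\varpi(\Omega)$ if and only if $\Hom(\Theta D,G)=0$ for every $\Omega$-lens $D$.
\end{lemma}

\begin{proof}
The lenses are small $\gamma$-sheaves. If $O$ misses the walls, then $\Theta D$ is, up to shift, the image of $D$ under the map $\varepsilon\eta\mapsto\eta$. The claim then follows from Lemma~\ref{cube}(b).

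In general, enclose $O$ in a small box $(a,b]$ with $b$ generic. Choose $\vartheta$ so that the translate of this box by $\vartheta\one$ misses the walls. By Lemma~\ref{cube}(c), it suffices to show that the functors
\[
D\mapsto\rho_\vartheta\Theta D\qquad\text{and}\qquad D\mapsto\Theta(D+\vartheta\one)
\]
agree up to shift on $\gamma$-sheaves supported in the box. Both preserve colimits. Every such sheaf is canonically a colimit of the sheaves $D_\theta=\bC_{(\theta,b]}$, with $\theta$ generic. So it suffices to compare the two functors on the diagram of the $D_\theta$.

In one variable, $\Theta D_\theta$ is a shifted constant sheaf on a relatively compact interval in $Q$. As a conic sheaf, it is constant on a region bounded by two half-parabolas tangent at the origin. So its $\ssp$ consists of the rays at the angles $\theta$ and $b$. By Lemma~\ref{cube}(a), whose proof applies to any such set, the objects supported on two given nonreal rays form the category of complexes of vector spaces. Our two objects are supported on the same rays and have endomorphisms $\bC$, so they agree up to shift. Taking external products gives the same conclusion in $N$ variables.

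By Lemma~\ref{fold}, in either diagram the complex of morphisms from the object at $\theta'$ to the object at $\theta\le\theta'$ is $\bC$, in degree $0$, and it is spanned by the transition map. Hence the shift does not depend on $\theta$. The two diagrams then differ by a $1$-cocycle of the indexing poset with values in $\bC^*$. The poset is directed, so the diagrams are isomorphic.
\end{proof}

\begin{lemma}\label{support}
An object $G\in\cS$ lies in $\cS_{\bar\bL}$ if and only if $\Psi G\in\Sh_\bL(\bR^N)$.
\end{lemma}

\begin{proof}
Put $\cN=\Psi G$. By \eqref{split} and Lemma~\ref{lens},
\[
\SSp(\cN)\cap\{p>0\}=\varpi^{-1}\big(\ssp(G)\cap(\bC^*)^N\big)+\tfrac12\bZ^N .
\]
Since $\bL$ is invariant under $\frac12\bZ^N$, the two conditions agree where all $p_i>0$. We show that neither can fail only on the boundary.

Suppose that $\ssp(G)\setminus\bar\bL$ is nonempty and lies in the coordinate hyperplanes. Choose a point of it with the fewest vanishing coordinates. Near this point $\ssp(G)$ lies in a symplectic submanifold $\{x_i=0\}$, which contradicts involutivity.

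Suppose that $\SSp(\cN)\setminus\bL$ is nonempty and lies in $\bigcup\{p_i=0\}$. Choose a point $(\theta,p)$ of it with the fewest vanishing $p_i$, and an index $i$ with $p_i=0$. The set $\bL\cap\{p_i=0\}$ is invariant under translation in $\theta_i$, so the line $(\theta+\bR e_i,p)$ misses $\bL$. By minimality, $\SSp(\cN)\subset\{p_i=0\}$ near this line. By \cite[Proposition 6.6.2]{KS}, at each point of the line $\cN$ is microlocally isomorphic to a sheaf that is constant in $\theta_i$.

The cone of $\tr_{ce_i}$ is the convolution of $\cN$ with a half-open interval of length $c$. This convolution kills sheaves that are constant in $\theta_i$, and it moves microsupport by at most $c$ along $e_i$. So for small $c$ this cone has no microsupport on a given compact segment of the line. Composing, we see that the cone of $\tr_{e_i/2}$ has no microsupport on the line.

On the other hand, $\tr_{e_i/2}$ is null-homotopic on $\cN\otimes K$, because it is an entry of the differential of $K$. By adjunction it vanishes on $\cN=\Psi G$. So $\cN$ is a summand of its cone, which is a contradiction.
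\end{proof}

\subsection{The equivalence}\label{last}

\begin{proposition}\label{even}
For an even fan, $\Theta\kappa:\MF^\infty\to\cS_{\bar\bL}$ is an equivalence. For $\sigma$ interior, $\theta\in\sigma^\perp$ generic and $p$ in the relative interior of $\sigma$, we have $\varpi(\theta,p)\in\ssp(\Theta\kappa E)$ if and only if $\Hom(\Os_{\sigma,\theta},E)\ne0$.
\end{proposition}

\begin{proof}
The functor $\Theta\kappa$ is exact and preserves sums, so it is defined on the coderived category. By Lemma~\ref{fold}, $\Psi\Theta\kappa E=\kappa UE$, which lies in $\Sh_\bL$. By Lemma~\ref{support}, $\Theta\kappa E\in\cS_{\bar\bL}$.

For a graded line bundle $\mathcal L$, the equivalence \eqref{ccc} gives
\[
\Hom(\mathcal L\otimes K,E)=\Hom(\mathcal L,UE)=\Hom(\kappa\mathcal L,\Psi\Theta\kappa E)=\Hom(\Theta\kappa(\mathcal L\otimes K),\Theta\kappa E).
\]
The sheaf $\Os_{\sigma,\theta}$ is killed by each $w_i^{1/2}$, so it is a summand of $\Os_{\sigma,\theta}\otimes K$. By its Koszul resolution and Lemma~\ref{generation}(a), the objects $\mathcal L\otimes K$ generate $\MF^\infty$. Hence $\Theta\kappa$ is fully faithful, and its image is closed under colimits.

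Suppose that $G\in\cS_{\bar\bL}$ is right orthogonal to the image. Then $\Hom(\kappa\mathcal L,\Psi G)=0$ for all $\mathcal L$. By Lemma~\ref{support}, $\Psi G$ lies in $\Sh_\bL$, and the $\kappa\mathcal L$ generate this category. So $\Psi G=0$, and $G=0$ by Lemma~\ref{fold}. This proves the equivalence.

For the last claim, take $E$ with locally free components. The point $\theta$ is off the walls, so modulo $\bZ^N$ it equals $\varepsilon\eta$ with $\eta\in Q$. We compute the microstalk of $\Theta\kappa E$ at $(\eta,\varepsilon p)$ term by term. The terms of $\Theta\kappa E$ are indexed by a sign vector and a chart of $X_\Sigma$. A sign vector other than $\varepsilon$ contributes nothing, because its microsupport lies in a different closed orthant. Neither does a chart whose cone does not contain $\sigma$.

For each remaining term, the microstalk is, up to a common shift, the total cofiber of the multiplications by $y_\alpha$, $\alpha\in\sigma$, starting in weight $k(\theta)$. So the microstalk of $\Theta\kappa E$ is the \v Cech complex of $E|_{V_\sigma}$ in weight $k(\theta)+\sum_{\alpha\in\sigma}e_\alpha$. By the Koszul resolution of $\Os_{\sigma,\theta}$, this complex is a shift of $\Hom(\Os_{\sigma,\theta},E)$.
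\end{proof}

\begin{theorem}\label{Bside}
For every fan $\Sigma$, there is an equivalence $\cW(\bC^N,\Lambda_\Sigma)\simeq\MF(Y_\Sigma,w)$.
\end{theorem}

\begin{proof}
The fan $2\Sigma$, with vectors $2\alpha$, is even. By Lemma~\ref{cube}(a) and Proposition~\ref{even},
\[
\cW(\bC^N,\Lambda_{2\Sigma})\simeq\MF(Y_{2\Sigma},w).
\]
We have $\Lambda_\Sigma\subset\Lambda_{2\Sigma}$. The strata of cones that are not interior are subcritical. The Legendrian part of $\Lambda_{2\Sigma}\setminus\Lambda_\Sigma$ therefore comes from the pairs $(\sigma,\theta)$ for $2\Sigma$ such that $\sigma$ is interior and $k(\theta)$ has an even entry indexed by $\sigma$.

By Proposition~\ref{even}, the linking discs of these strata have the same right orthogonal in $\MF^\infty$ as the corresponding objects $\Os_{\sigma,\theta}$. Both collections consist of compact objects, so they split-generate the same subcategory. By Lemma~\ref{generation}(b) this subcategory is $\langle\cK\rangle$. Now take the quotient by it, using (W2) on one side and Lemma~\ref{generation}(c) on the other.
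\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By Lemma~\ref{reduction} we may assume that $m=n$ and $r\ge2$. Theorems~\ref{Aside} and \ref{Bside} then give
\[
\cW(Z)\simeq\cW(\bC^N,\Lambda_T)\simeq\MF(Y_T,w).\qedhere
\]
\end{proof}

\appendix
\section{Proof that critical points do not escape to infinity}

\begin{lemma}\label{infinity}
Let $\mathcal F$ be a compact semialgebraic set of nondegenerate systems with nonzero constant terms and the same Cayley polytope, and let $C>0$. Consider the points $z\in\bC^n$ for which some $f\in\mathcal F$ and $\mu\in\bC^r$ satisfy the following conditions.
\begin{itemize}
\item[(i)] For all $i$, we have $\big|\,|z_i|^2-\sum_j\mu_jz_i\partial_if_j(z)\big|\le C$.
\item[(ii)] For each $j$, either $|\mu_jf_j(z)|\le C$, or else $\mu_jf_j(z)\le0$ and $|\mu_j|\le C|f_j(z)|$.
\end{itemize}
These points form a bounded set.
\end{lemma}

\begin{proof}
Suppose not. The curve selection lemma gives a curve of solutions $(z,f,\mu)$, expanded in Laurent series in a parameter $c\to0^+$, along which $|z|\to\infty$. Discard the coordinates of $z$ that vanish identically; this amounts to passing to a face of $P$. Write $z_i\sim z_i^0c^{-a_i}$ with $z_i^0\ne0$, so that $\max a_i>0$.

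Let $d_j\ge0$ be the largest $a$-degree of a monomial of $f_j$. Let $f_j^a$ be the part of degree $d_j$ of the limit of $f_j$. Then
\[
f_j=c^{-d_j}\big(f_j^a(z^0)+o(1)\big),\qquad z_i\partial_if_j=c^{-d_j}\big((z_i\partial_if_j^a)(z^0)+o(1)\big).
\]
Put $h_j=\mu_jc^{-d_j}$ and $h=\max|h_j|$. Multiply (i) by $a_i$ and sum over $i$. Euler's identity gives
\[
\sum_ia_i|z_i|^2=\sum_jd_j\mu_jf_j+o(h)+O(1).
\]
The left side is asymptotic to $(\max a_i)|z|^2$. By (ii), each $\mu_jf_j$ is bounded or nonpositive. It follows that $|z|^2=o(h)$, and that $d_j\mu_jf_j=o(h)$ for every $j$. If $d_j=0$, then $f_j$ is bounded, and so is $\mu_jf_j$ by (ii). Thus $\mu_jf_j=o(h)$ for all $j$.

Let $h_j^0=\lim h_j/h$, and let $J$ be the nonempty set of $j$ with $h_j^0\ne0$. We have shown that $f_j^a(z^0)=0$ for $j\in J$. Dividing (i) by $h$ gives $\sum_{j\in J}h_j^0\,df_j^a(z^0)=0$. So $\sum_{j\in J}t_jf_j^a$ has a critical point in the torus. This polynomial is the part on a face of $P$ of the limit of $W$, which contradicts nondegeneracy.
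\end{proof}

\end{document}
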